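\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\wt}[1]{\widetilde{#1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

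\title{The Spectral Kuznetsov Kernels on Real Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F72; Secondary 22E30, 33C70}

\begin{document}

\begin{abstract}
Buttcane wrote the weight functions of the $SL(3,\R)$ Kuznetsov formula as integrals of the test function against power series.
We prove the corresponding theorem for every real reductive group, every relevant Bruhat cell and every principal series.
The group may be complex, non-quasi-split or non-linear, and in general the kernels are matrices.
For complex groups they are sums of products of a holomorphic and an antiholomorphic series, with explicit gamma factors.
We also bound the terms of the series uniformly in the argument and in the spectral parameter, away from the walls.
\end{abstract}

\maketitle

A Kuznetsov formula compares Fourier coefficients of automorphic forms with Kloosterman sums, and to apply it one must understand the weights attached to those sums.
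Each weight is an iterated integral of Whittaker functions to which Fubini's theorem does not apply.
For $SL(3,\R)$, Buttcane \cite[Thm 1]{Bu1} showed that it is nevertheless the integral of the spectral test function against a power series of Bessel type.
Here we prove this for all real reductive groups.

In real rank one, kernels of this kind were constructed by Miatello and Wallach \cite{MW} from the Whittaker vectors of Goodman and Wallach \cite{GW}.
Bruggeman and Motohashi \cite{BM} expressed the $SL(2,\C)$ kernel through products of two $J$-Bessel functions.
In higher rank, Buttcane treated the other representations of $GL(3,\R)$ \cite{Bu2}, formulated conjectures for $GL(n,\R)$ \cite{Bu3}, and obtained the kernels and their series for $GL(4,\R)$ \cite{Bu4}.
Kim \cite{Kim} recently gave oscillatory and Mellin--Barnes integrals for $GL(n,\R)$, which equal the kernels provided the latter exist in the conjectured form.
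Qi \cite{Qi} studied the closely related kernels of the Voronoi formula over $\R$ and $\C$.

Let $G$ be a real reductive group with Iwasawa decomposition $NA\bK$, and let $\psi,\psi'$ be non-degenerate unitary characters of $N$.
Let $\pi_\tau$ be the principal series attached to an irreducible representation $\tau=\sigma\otimes e^\lambda$ of $MA$ on a space $V$.
Write $\Omega_\tau,\Omega'_\tau:\pi_\tau\to V$ for the Jacquet integrals for $\psi$ and $\psi'$, and put $W_f(g)=\Omega'_\tau(\pi_\tau(g)f)$.
A relevant element $x$ of the normalizer of $A$ determines a subgroup $U\subset N$, and the weight function is
\begin{equation}\label{eq:weight}
\mathcal H(x)=\int_U\Bigl(\int W_{f_\lambda}(xu)\,d\nu(\lambda)\Bigr)\psi(u)^{-1}du .
\end{equation}
Here $\nu$ is a measure on $\fa_\C^*$, typically a test function times the spectral measure, and $f_\lambda\in\pi_\tau$ is a measurable family.
We read the outer integral as a limit of smooth truncations (Section \ref{sect:general}); it is the ordinary integral whenever that converges absolutely.

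The kernel is built from two objects, both defined in Section \ref{sect:back}.
The first is the scattering matrix $S(w,\tau)$ in the functional equation of $\Omega_\tau$, with its analogue $S'$ for $\psi'$.
The second is a series $J(x,\tau)=\sum_{k\ge0}J_k(x,\tau)$ with $J_0=1$, whose terms are rational in $\lambda$ and are given by the finite linear systems \eqref{eq:gram}.
We write $\|f\|_m$ for the $C^m$ norm of $f$ on $\bK$.

\begin{thm}\label{thm:main}
Fix $\sigma$ and a relevant element $x$.
\begin{enumerate}
\item There is an entire function $\lambda\mapsto K(x,\tau)\in\End(V)$, polynomially bounded for bounded $\Re\lambda$, such that
\[ \mathcal H(x)=\int K(x,\tau)\,\Omega_\tau(f_\lambda)\,d\nu(\lambda) \]
whenever $\Re\lambda$ is bounded on the support of $\nu$ and $\int(1+|\lambda|)^m\|f_\lambda\|_m\,d|\nu|<\infty$ for all $m$.
\item As meromorphic functions of $\lambda$,
\begin{equation}\label{eq:main}
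K(x,\tau)=\sum_{w\in W/W_x}S'(w,\tau)^{-1}\,J(x,\tau^w)\,S(x,\tau^w)\,S(w,\tau).
\end{equation}
Outside a locally finite union of hyperplanes we have $J_k(x,\tau)\ll C^k/k!^2$, locally uniformly in $\lambda$.
\end{enumerate}
\end{thm}

No holomorphy or smoothness of the test function is required.

Now let $F=\R$ or $\C$, and let $G$ be the group of $F$-points of a split connected reductive group with a pinning.
Take $\psi=\psi'$ equal to $\psi_F(r)=\exp(2\pi i\operatorname{tr}_{F/\R}r)$ on each simple root subgroup, and use self-dual measures.
The relevant elements are then of the form $x=l\dot w$, with $l$ in the maximal torus and $\dot w$ the Tits representative formed from $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.
Put $y=(\alpha(l))_{\alpha\text{ simple}}$, and let $\delta_N$ be the modulus character of $N$.
For a character $\xi$ of $F^\times$ set $\Gamma_F(\xi)=\int_F\xi(r)\psi_F(r)\,dr/|r|_F$, defined by analytic continuation.
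Thus, for $\epsilon\in\{0,1\}$ and $a-b\in\Z$,
\begin{align*}
\Gamma_\R(|r|^s\sgn(r)^\epsilon)&=2i^\epsilon(2\pi)^{-s}\Gamma(s)\cos\tfrac\pi2(s-\epsilon),\\
\Gamma_\C(r^a\bar r^b)&=i^{a-b}(2\pi)^{1-a-b}\,\Gamma(a)/\Gamma(1-b).
\end{align*}

\begin{thm}\label{thm:complex}
In this setting
\[ K(x,\tau)=\delta_N(l)^{1/2}\sum_{s\in W/W_x}\tau^s(l)\,J(x,\tau^s)\prod_{\alpha>0,\ w^{-1}\alpha<0}\Gamma_F\bigl((\tau^s\circ\alpha^\vee)^{-1}\bigr). \]
There is an entire power series $\sJ_w(y,\mu)$ in $y$, meromorphic in $\mu$ and the same for both fields, such that
\[ J(x,\tau)=\begin{cases}\sJ_w(y,\mu)&\text{if $F=\R$ and $d\tau=\mu$,}\\
\sJ_w(y,\mu)\,\sJ_w(\bar y,\mu')&\text{if $F=\C$ and $\tau(l)=l^\mu\bar l^{\mu'}$.}\end{cases} \]
With $\mu_{ij}=\mu_i-\mu_j$ and $y_i=l_i/l_{i+1}$, the series for the long element of $GL(3)$ is
\begin{equation}\label{eq:long}
\sum_{n_1,n_2\ge0}\frac{(1+\mu_{13})_{n_1+n_2}\,(-4\pi^2y_1)^{n_1}(-4\pi^2y_2)^{n_2}}{n_1!\,n_2!\,(1+\mu_{12})_{n_1}(1+\mu_{13})_{n_1}(1+\mu_{13})_{n_2}(1+\mu_{23})_{n_2}},
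\end{equation}
and the series for $w=\left(\begin{smallmatrix}&I_{n-1}\\1&\end{smallmatrix}\right)$ in $GL(n)$ is
\begin{equation}\label{eq:voronoi}
\sum_{k\ge0}\frac{((2\pi i)^ny_{n-1})^k}{\prod_{j=1}^n(1+\mu_{jn})_k}.
\end{equation}
\end{thm}

This gives the kernels for $GL(n)$ at every archimedean place of a number field.
For spherical representations the gamma factors are
\[ \Gamma_\R(|\cdot|^{-a})=\frac{-\pi(2\pi)^a}{\Gamma(1+a)\sin\frac\pi2a},\qquad
\Gamma_\C(|\cdot|_\C^{-a})=\frac{-2\pi^2(2\pi)^{2a}}{\Gamma(1+a)^2\sin\pi a}. \]
For $SL(3,\R)$ we thus recover the series and sine factors of \cite[Thm 1]{Bu1}, up to the normalization of coordinates and measures.
The additional torus integral in that paper is evaluated by Stade's formula after Theorem \ref{thm:main} has been applied inside it.

The last theorem says when the series is also an asymptotic expansion in the spectral parameter.
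Let $\Lambda$ be the infinitesimal character of $\pi_\tau$.
The sizes $y_\gamma$ of the coordinates of $x$ and the positive integers $h_\gamma$ are defined in Section \ref{sect:groups}.

\begin{thm}\label{thm:uniform}
For $\delta>0$ there are constants $C$ and $T_0$, depending only on $G$, $\psi$ and $\delta$, with the following property.
If $T=|\Lambda|\ge T_0$ and $|\Im\ang{\lambda,\alpha}|\ge\delta T$ for all roots $\alpha$, then for all relevant $x$ and all $k\ge0$,
\[ \|J_k(x,\tau)\|\le\frac1{k!}\Bigl(C\sum_\gamma\frac{y_\gamma}{(k+T)^{h_\gamma}}\Bigr)^k. \]
\end{thm}

In particular $J=1+o(1)$ as soon as $y_\gamma=o(T^{h_\gamma})$ for all $\gamma$.
We have $h_\gamma=1$ in \eqref{eq:long} and $h_\gamma=n-1$ in \eqref{eq:voronoi}, and the linear terms show that this range is sharp in both cases.

The method of \cite{Bu1,Bu4} is to find and solve a closed system of differential equations for the kernel.
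On the smaller cells this is already delicate for $GL(4,\R)$, and for non-split groups $x$ may also vary in compact directions.
We use instead a single Fuchsian equation which does not close up: its unknown is the regularized $u$-integral with an arbitrary amplitude.
The perturbing terms have lower order than the indicial part, and this forces the asymptotic expansion to converge to the kernel.

The regularization is in the spirit of the stability theorem of Lapid and Mao \cite{LM}.
The asymptotic expansion follows the method of Casselman and Wallach \cite[\S15.2]{W2}, and the convergence proof borrows the shrinking analytic norms used for Fuchsian Cauchy problems \cite{BG}.
The use of Verma modules comes from \cite{GW,MW}.
We do not obtain Mellin--Barnes integrals.
Outside Theorem \ref{thm:complex} we leave $S$ as a product of rank-one matrices; for trivial $\sigma$ these are known quotients of gamma functions \cite{Ha}.

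\section{Background}\label{sect:back}

\subsection{Groups and characters}\label{sect:groups}
Throughout, $G$ is real reductive of inner type in the sense of \cite[Ch.~2]{W1}.
This includes the real points of connected reductive groups and all connected semisimple Lie groups with finite center.
Let $L=MA$ be the centralizer of $A$, $W$ the Weyl group, $\Delta$ the simple roots for $N$, and $\rho$ the half-sum of the positive roots with multiplicities.
A bar denotes the opposite unipotent group.

Choose $h\in\fa\cap[\fg,\fg]$ with $\alpha(h)=1$ for all $\alpha\in\Delta$.
By \emph{weight} we mean an eigenvalue of $\operatorname{ad}h$, and we write $\fg=\bigoplus\fg_j$ accordingly.
The differential $d\psi$ is non-zero on each simple root space and vanishes on $\fg_j$ for $j\ge2$.
We extend it by zero to $\fg_j$ for $j\le0$.

Fix $I\subsetneq\Delta$; the case $I=\Delta$ is the trivial term, which involves no integral.
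Let $H\in\fa\cap[\fg,\fg]$ satisfy $\alpha(H)=0$ on $I$ and $\alpha(H)=1$ on $\Delta\setminus I$.
Let $L_I$ be its centralizer and $L_IU$ the corresponding standard parabolic subgroup.
Put $N_I=N\cap L_I$, and let $\rho_I$ and $w_I$ be the half-sum and the long element for $L_I$.
Set
\[ \fn'=\fn_I\oplus\bar\fu,\qquad \bar\fn'=\bar\fn_I\oplus\fu. \]
An element $x$ normalizing $A$ is \emph{relevant} of type $I$ if $\Ad(x^{-1})\fn=\fn'$ and the character $\psi_x(n)=\psi'(xnx^{-1})$ agrees with $\psi$ on $N_I$.
As is well known, the usual compatibility condition for Kloosterman sums forces $x$ to have this form for some $I\subset\Delta$.
We put $H'=\Ad(x)H$ and let $W_x$ be its stabilizer in $W$.

The simple roots of $\fn'$ outside $I$ are the roots $\gamma\in-w_I(\Delta\setminus I)$.
They satisfy $\gamma(H)=-1$, and we set
\[ h_\gamma=-\gamma(h)\ge1,\qquad y_\gamma=\bigl\|d\psi_x|_{\fg_\gamma}\bigr\|. \]

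\subsection{Whittaker functions}
Let $\sigma$ be an irreducible unitary representation of $M$ on $V$, and let $\lambda\in\fa^*_\C$.
The space $\pi=\pi_\tau$ consists of the smooth $f:G\to V$ with $f(\bar nmag)=a^{\lambda-\rho}\sigma(m)f(g)$.
For bounded $\Re\lambda$, $g\in G$ and $X\in\fg$,
\begin{equation}\label{eq:growth}
\|\pi(g)f\|_m\ll(1+|\lambda|)^m\|g\|^{O_m(1)}\|f\|_m,\qquad\|\pi(X)f\|_m\ll(1+|\lambda|)\|f\|_{m+1}.
\end{equation}
Extension by zero from the open cell embeds $C_c^\infty(N,V)$ in $\pi$.

We use the following facts from \cite[\S15.4]{W2}.
The integral
\[ \Omega_\tau(f)=\int_Nf(n)\psi(n)^{-1}dn \]
converges absolutely for strictly antidominant $\Re\lambda$ and extends to an entire family of continuous maps.
For every $\lambda$, each continuous $\psi$-Whittaker functional on $\pi$ equals $\xi\circ\Omega_\tau$ for a unique $\xi\in V^*$.
The same holds for $L_I$, and we write $\Omega^I(f)$ for the continuation of $\int_{N_I}f(n)\psi(n)^{-1}dn$.

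For $w$ normalizing $A$, put $\tau^w(l)=\tau(wlw^{-1})$.
The intertwining operator
\[ M_w:\pi_\tau\to\pi_{\tau^w},\qquad M_wf(g)=\int_{N\cap w\bar Nw^{-1}}f(nwg)\,dn, \]
is meromorphic in $\lambda$ and generically invertible \cite[Ch.~10]{W2}.
The scattering matrices are defined by
\[ \Omega_{\tau^w}\circ M_w=S(w,\tau)\,\Omega_\tau,\qquad\Omega'_{\tau^w}\circ M_w=S'(w,\tau)\,\Omega'_\tau. \]
Like $M_w$, they factor along a reduced word into rank-one pieces.
In \eqref{eq:main} only the measure defining $M_x$ matters.
We choose it so that $dn=du'\,dn_1$ for $n=u'\,xn_1x^{-1}$ with $u'\in x\bar Ux^{-1}$ and $n_1\in N_I$.

\subsection{The enveloping algebra}
Let $\ft$ be a Cartan subalgebra of $\mathfrak m$, and let $W_\C$ be the Weyl group of $\fg_\C$ with respect to $\ft\oplus\fa$.
Then $\Lambda=\Lambda_\sigma+\lambda$, where $\Lambda_\sigma\in i\ft^*$ is the infinitesimal character of $\sigma$.
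Put
\[ P(s)=\prod_{H''\in W_\C H}\bigl(s-\rho(H)+\Lambda(H'')\bigr),\qquad d=\deg P. \]

The polynomial $\prod_{H''}(X-H'')$ has $W_\C$-invariant coefficients and vanishes at $X=H$.
Let $z_i$ be the central element of $\cU(\fg)$, of degree at most $i$, which corresponds to the coefficient of $X^{d-i}$ under the Harish-Chandra isomorphism.
By transitivity of the Harish-Chandra homomorphisms, $\sum z_i(H+\rho(H))^{d-i}$ lies in $\bar\fu\,\cU(\fg)$.
It has degree at most $d$ and commutes with $\fa$.
By the Poincar\'e--Birkhoff--Witt theorem,
\begin{equation}\label{eq:central}
(-1)^d\sum_{i=0}^dz_i(H+\rho(H))^{d-i}=\sum_YYE_Y,
\end{equation}
where $Y$ runs over monomials of length $j\ge1$ in root vectors of $\bar\fu$, and $E_Y\in\cU(\fg)$ has degree at most $d-j$ and weight opposite to that of $Y$.
The $E_Y$ depend on neither $x$ nor $\tau$.
We put
\begin{equation}\label{eq:Ej}
E_j=\sum_{Y\text{ of length }j}d\psi_x(Y)\,E_Y .
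\end{equation}
A monomial contributes only if each of its factors belongs to one of the roots $\gamma$ of Section \ref{sect:groups}.

\subsection{The power series}\label{sect:series}
Put $\tau^\sharp=\tau^x\otimes e^{2\rho_I-\rho}$, and let $\pr:\cU(\fg)\to\cU(\fl)$ be the projection along $\fn'\cU(\fg)+\cU(\fg)\bar\fn'$.
For each eigenvalue $\beta$ of $\fa$ on $\cU(\bar\fn')$, choose bases $Z_b$ of $\cU(\bar\fn')_\beta$ and $Y_a$ of $\cU(\fn')_{-\beta}$.
Define $c_b\in\End(V)$ by
\begin{equation}\label{eq:gram}
\sum_bc_b\,\tau^\sharp\bigl(\pr(Z_bY_a)\bigr)=d\psi_x(Y_a)\qquad\text{for all }a.
\end{equation}
The matrix of this system is the Shapovalov matrix of a generalized Verma module.
It is invertible unless $\Lambda$ is integral on some coroot of $\fg_\C$ outside $\fl_\C$ \cite[Thm 9.12]{Hu}.
In particular it is invertible when $\Im\lambda$ is regular.

Define a linear form $\kappa$ on $\cU(\bar\fn')$ by $\kappa(DX)=\epsilon(D)\,d\psi(X)$ for $D\in\cU(\bar\fn_I)$ and $X\in\cU(\fu)$, where $\epsilon$ is the constant term.
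We set
\[ J_\beta=\sum_bc_b\,\kappa(Z_b),\qquad J_k(x,\tau)=\sum_{\beta(H)=k}J_\beta. \]
The last sum is finite, since $J_\beta=0$ unless $\beta$ occurs in $\cU(\fu)$.
Thus $J_k$ is rational in $\lambda$, and it is a homogeneous polynomial of degree $k$ in $d\psi_x|_{\bar\fu}$.

\section{The weight functions}

\subsection{Integration by parts}
Identify $U$ with $N_I\backslash N$.
Take exponential coordinates $u_i$ for a basis of root vectors of weights $d_i$, and grade polynomials by $\deg u_i=d_i$.
For $X\in\fg_j$ with $j\ge1$, right translation gives a divergence-free vector field $R_X=\sum p_i\partial_i$ on $U$, with $p_i$ homogeneous of degree $d_i-j$.

For a continuous linear map $\eta:\pi\to V$ and $\varphi\in C_c^\infty(U,\pi)$, put
\[ \ang{\eta,\varphi}=\int_U\eta\bigl(\pi(u)\varphi(u)\bigr)\psi(u)^{-1}du . \]
Suppose that
\begin{equation}\label{eq:NI}
\eta\circ\pi(n)=\psi(n)\eta\qquad(n\in N_I).
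\end{equation}
Then $n\mapsto\eta(\pi(n)f)\psi(n)^{-1}$ is a function on $N_I\backslash N$, and integration by parts gives
\begin{equation}\label{eq:ibp}
\ang{\eta,\pi(X)\varphi}=\ang{\eta,(d\psi(X)-R_X)\varphi}\qquad(X\in\fn).
\end{equation}

We assign orders to the following \emph{elementary operators} on $\varphi$:
\begin{itemize}
\item multiplication by a homogeneous polynomial of degree $i$ has order $i$;
\item $R_X$, for $X\in\fg_j$ with $j\ge1$, has order $1-j$;
\item $\pi(Z)$, for $Z\in\fg_j$ with $j\le0$, has order $1-j$.
\end{itemize}
An operator has order at most $r$ if it is a linear combination of products of elementary operators whose orders sum to at most $r$.

\begin{lem}\label{lem:order}
Let $E\in\cU(\fg)$ have degree at most $m$ and weight $b$.
There is an operator $\wt E$ of order at most $m-b$, given by an expression independent of $\tau$, such that $\ang{\eta\circ\pi(E),\varphi}=\ang{\eta,\wt E\varphi}$ for all $\eta$ satisfying \eqref{eq:NI}.
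\end{lem}

\begin{proof}
The left side is $\ang{\eta,\pi(\Ad(u^{-1})E)\varphi}$.
Write $\Ad(u^{-1})E$ as a sum of terms $p(u)X_1\cdots X_a$ with $a\le m$, $X_i\in\fg_{j_i}$ and $p$ homogeneous of degree $\sum j_i-b$, placing the factors with $j_i\ge1$ on the left.
Remove those factors one at a time by \eqref{eq:ibp}.
Since $d\psi(X_i)=0$ unless $j_i=1$, each $X_i$ contributes order $1-j_i$.
The total order is $a-b\le m-b$.
\end{proof}

If the factors of $Y$ belong to the roots $\gamma_1,\dots,\gamma_j$, it follows that
\begin{equation}\label{eq:orderE}
\wt{E_Y}\text{ has order at most }d-j-\sum_ih_{\gamma_i}\le d-2j .
\end{equation}

\subsection{The general term}\label{sect:general}
For $Y\in\bar\fu\cap\fg_{-j}$, the proof of Lemma \ref{lem:order} gives $\wt Y=q_Y+B_Y$.
Here
\[ q_Y(u)=d\psi(\Ad(u^{-1})Y) \]
is a purely imaginary polynomial, homogeneous of degree $j+1$.
The operator $B_Y$ is a sum of terms $R_X\circ p$ with $X\in\fg_i$ and $\deg p=i+j$, and terms $\pi(Z)p$ with $\deg p\le j$.

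\begin{lem}\label{lem:zero}
The only common zero in $U$ of the $q_Y$, $Y\in\bar\fu$, is $u=1$.
\end{lem}

\begin{proof}
Use an invariant form to identify $-i\,d\psi$ with some $X_\psi\in\fg_{-1}$.
This element has a non-zero component in every $\fg_{-\alpha}$, $\alpha\in\Delta$.
At a common zero we have $\Ad(u)X_\psi\in\fl_I+\bar\fu$.
Write $u\in\bar NLw\bar n$ with $\bar n\in\bar N$, so that $\Ad(w\bar n)X_\psi\in\fl_I+\bar\fu$.
Since $\Ad(\bar n)X_\psi-X_\psi$ has weights at most $-2$, we get $(w\alpha)(H)\ge0$ for all $\alpha\in\Delta$.
Thus $w^{-1}H$ is dominant, and so equals $H$.
Hence $u\in L_I\bar U\cap U=\{1\}$.
\end{proof}

Let $Y_i\in\fg_{-j_i}$ be a basis of $\bar\fu$, and let $\ell$ be a common multiple of the $j_i+1$.
For $\varrho\ge1$ put
\[ Q=\sum_i|q_{Y_i}|^{2\ell/(j_i+1)},\qquad\ang u_\varrho=(\varrho^{2\ell}+Q(u))^{1/2\ell}. \]
The polynomial $Q$ is homogeneous of degree $2\ell$, and Lemma \ref{lem:zero} gives $\ang u_\varrho\asymp\varrho+\sum|u_i|^{1/d_i}$.

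Let $\cS^m$ be the Fr\'echet space of \emph{symbols}: smooth $\varphi:U\to\pi$ with $\|\partial^a\varphi(u)\|_n\ll\ang u_1^{m-\sum a_id_i}$ for all $a$ and $n$.
We regard $f\in\pi$ as a constant symbol.
Choose $\chi\in C_c^\infty(U)$ equal to $1$ near the identity, and put $\chi_R(u)=\chi(R^{-h}uR^h)$ for $R\ge1$.
These are the truncations used in \eqref{eq:weight}.
If $\varphi\in\cS^m$, then $\chi_R\varphi$ is bounded in $\cS^m$ and tends to $\varphi$ in $\cS^{m+1}$.

\begin{lem}\label{lem:reg}
Suppose $\eta\circ\pi(Y)=\vartheta(Y)\eta$ for $Y\in\fn'$, where $\vartheta$ agrees with $d\psi$ on $\fn_I$.
Then $\ang{\eta,\varphi}:=\lim_{R\to\infty}\ang{\eta,\chi_R\varphi}$ exists, is independent of $\chi$, and is continuous on each $\cS^m$.
\end{lem}

\begin{proof}
We have $1=\varrho^{2\ell}\ang u_\varrho^{-2\ell}+\sum q_{Y_i}a_i$ with $a_i=\pm q_{Y_i}^{2\ell/(j_i+1)-1}\ang u_\varrho^{-2\ell}$.
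Put
\[ \cT\varphi=\varrho^{2\ell}\ang u_\varrho^{-2\ell}\varphi+\sum_i\bigl(\vartheta(Y_i)-B_{Y_i}\bigr)(a_i\varphi). \]
Since $\ang{\eta,\wt Y\varphi}=\vartheta(Y)\ang{\eta,\varphi}$, we get
\begin{equation}\label{eq:T}
\ang{\eta,\varphi}=\ang{\eta,\cT^n\varphi}
\end{equation}
for compactly supported $\varphi$ and all $n$.
The operator $\cT$ maps $\cS^m$ continuously to $\cS^{m-1}$.
By \eqref{eq:growth}, for large $n$ the right side of \eqref{eq:T} converges absolutely and is continuous on $\cS^{m+1}$.
\end{proof}

By continuity, \eqref{eq:ibp} and \eqref{eq:T} hold for all symbols, the latter for every $\varrho$.

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
First apply Lemma \ref{lem:reg} with $I=\emptyset$ and $\eta(f)=f(1)$.
By \eqref{eq:growth} and \eqref{eq:T}, $\ang{\eta,f}$ is entire in $\lambda$ for fixed $f|_\bK$, and for bounded $\Re\lambda$ it is $O((1+|\lambda|)^m\|f\|_m)$ for some $m$.
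It agrees with the Jacquet integral in the region of convergence, so $\Omega_\tau$ satisfies this bound.
The same holds for $\Omega'_\tau$.

Now take $\eta=\Omega'_\tau\circ\pi(x)$.
In the same way, $\ang{\eta,f}$ is entire, and $\ang{\eta,\chi_Rf}$ satisfies a bound of the same shape uniformly in $R$.
By \eqref{eq:ibp}, $f\mapsto\ang{\eta,f}$ is a $V$-valued Whittaker functional.
Hence
\begin{equation}\label{eq:Kdef}
\ang{\eta,f}=K(x,\tau)\,\Omega_\tau(f)
\end{equation}
for a unique $K(x,\tau)\in\End(V)$.
Testing on fixed elements of $C_c^\infty(N,V)$ shows that $K$ is entire and polynomially bounded.
Finally, insert $\chi_R$ in \eqref{eq:weight}, apply Fubini's theorem, and let $R\to\infty$ by dominated convergence.
\end{proof}

\subsection{Long products of operators}
The next estimate takes the place of a finite system of differential equations.

\begin{lem}\label{lem:words}
Fix $\tau$, a $\bK$-finite $f\in\pi$, an integer $m_0$, and a finite set of operators, each with a given bound for its order.
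Let $\eta$ be as in Lemma \ref{lem:reg}, with $\vartheta$ in a fixed bounded set and $|\eta(\cdot)|\le\|\cdot\|_{m_0}$.
If $\cA$ is a product of at most $k$ of the operators, $k\ge1$, and their order bounds sum to $r$, then
\[ |\ang{\eta,\cA f}|\le C^kk^r, \]
with $C$ independent of $k$, $\cA$ and $\eta$.
\end{lem}

\begin{proof}
Take $\varrho=k$ and write $\ang u=\ang u_k\ge k$.
For a basis $X_i$ of $\fg$ and $v\in\pi$, put
\[ |v|_\varepsilon=\sum_{n\ge0}\frac{\varepsilon^n}{n!}\max\|\pi(X_{i_1}\cdots X_{i_n})v\|_{m_0}. \]
Since $f$ is real analytic on $G$, we have $|f|_{\varepsilon_0}<\infty$ for small $\varepsilon_0$.
Also $|\pi(X_i)v|_{\varepsilon'}\le|v|_\varepsilon/(\varepsilon-\varepsilon')$ for $\varepsilon'<\varepsilon$.

Fix $u\in U$, and consider the complex polydiscs $|z_i-u_i|\le\varepsilon\ang u^{d_i}$ with $\varepsilon\le\varepsilon_0$.
By joint homogeneity in $(u,\varrho)$, we may choose $\varepsilon_0$ independently of $u$ and $k$ so that $|\varrho^{2\ell}+Q(z)|\ge\frac12\ang u^{2\ell}$ on them.
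Measure a holomorphic $\varphi$ by the supremum of $|\varphi(z)|_\varepsilon$ on the polydisc.

Suppose we decrease $\varepsilon$ by $c/k$ at each differentiation, for a fixed $c>0$.
By Cauchy's estimate, $R_X$ with $X\in\fg_j$ multiplies the norm by $O(k\ang u^{-j})$.
The operator $\pi(Z)$ multiplies it by $O(k)$, and a polynomial of degree $i$ by $O(\ang u^i)$.
Therefore each of our operators of order at most $b$ costs a factor $O(\ang u^b)$, while $\cT$ costs $O(k/\ang u)$.

By \eqref{eq:growth}, $|\eta(\pi(u)v)|\ll\ang u^B\|v\|_{m_0}$ for some integer $B$.
Put $D=\sum d_i$ and $n=\max(r,0)+B+D+1$.
Since $n=O(k)$, each term of $\cT^n\cA$ involves $O(k)$ differentiations, so a sufficiently small $c$ keeps $\varepsilon\ge\varepsilon_0/2$.
Hence $\|\cT^n\cA f(u)\|_{m_0}\le C^kk^n\ang u^{r-n}$.
By \eqref{eq:T},
\[ |\ang{\eta,\cA f}|\ll C^kk^n\int_U\ang u^{B+r-n}du\ll C^kk^{r+B+D}, \]
and we absorb $k^{B+D}$ into $C^k$.
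\end{proof}

\subsection{The differential equation}\label{sect:de}
For $0<t\le1$ put $\eta_t=\Omega'_\tau\circ\pi(xt^{-H})$ and $\theta=t\,d/dt$.
Then
\begin{equation}\label{eq:rel}
\eta_t\circ\pi(H)=-\theta\eta_t,\qquad\eta_t\circ\pi(Y)=t^jd\psi_x(Y)\eta_t
\end{equation}
for $Y\in\fn'$ with $[H,Y]=-jY$.
Applying $\eta_t$ to \eqref{eq:central} gives
\begin{equation}\label{eq:ode0}
P(\theta)\eta_t=\sum_{j=1}^dt^j\,\eta_t\circ\pi(E_j).
\end{equation}

Put $F_t(\varphi)=\ang{\eta_t,\varphi}$.
We have $|\eta_t(\cdot)|\ll t^{-B_0}\|\cdot\|_{m_0}$ for some $B_0$ and $m_0$, and the characters in \eqref{eq:rel} stay bounded.
So
\[ \|\varphi\|_*=\sup_{0<t\le1}t^{B_0}|F_t(\varphi)| \]
is a continuous seminorm on each $\cS^m$.
By Lemma \ref{lem:order} and continuity, all symbols satisfy
\begin{equation}\label{eq:ode}
\theta F_t(\varphi)=-F_t(\wt H\varphi),\qquad P(\theta)F_t(\varphi)=\sum_{j=1}^dt^jF_t(\wt{E_j}\varphi).
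\end{equation}
Choose $c\in\R$ such that no root of $P$ has real part in $c+\Z$.

\begin{lem}\label{lem:fuchs}
For each $k\in\Z$ there is a unique finite expansion
\[ F_t(\varphi)=\sum_{\Re e<c+k}\ \sum_{m\ge0}t^e(\log t)^mF_{e,m}(\varphi)+r_k(t,\varphi) \]
with $N_k(\varphi):=\sup_tt^{-c-k}|r_k(t,\varphi)|<\infty$.
Each exponent is a root of $P$ plus a non-negative integer, and the $F_{e,m}$ are continuous on the symbol spaces.
If $f$ is $\bK$-finite, then $N_k(f)\le C^kk^{-2k}$ for large $k$.
\end{lem}

\begin{proof}
Uniqueness is clear.
We show by induction on $k$ that the expansion exists, and that its coefficients and $N_k(\varphi)$ are $O_k(\sum\|\cA\varphi\|_*)$.
Here $\cA$ runs over a finite set, depending on $k$, of products of $\wt H$ and the $\wt{E_j}$.
For $c+k\le-B_0$, take the empty expansion.

For the inductive step, insert the expansions of level $k-j$ on the right of the second equation in \eqref{eq:ode}.
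The explicit terms have a particular solution of the same type.
For the remainder $g=\sum_j t^jr_{k-j}(t,\wt{E_j}\varphi)$, invert each factor $\theta-e$ of $P(\theta)$ by
\[ g\mapsto t^e\int_0^tg(s)s^{-e-1}ds\qquad\text{or}\qquad g\mapsto-t^e\int_t^1g(s)s^{-e-1}ds, \]
according as $\Re e<c+k$ or $\Re e>c+k$.
This inverse has norm at most $|c+k-\Re e|^{-1}$ on functions that are $O(t^{c+k})$.
What is left of $F_t(\varphi)$ solves the homogeneous equation, and is controlled by the data already bounded together with $F_1(\wt H^i\varphi)$, $i<d$.
Its terms with $\Re e>c+k$ go into the remainder.
This completes the induction.

For $k$ greater than some $k_0$, every root satisfies $c+k-\Re e\ge k/2$, and no homogeneous solution enters the remainder.
Then
\[ N_k(\varphi)\le(2/k)^d\sum_{j=1}^dN_{k-j}(\wt{E_j}\varphi). \]
Starting from $\varphi=f$, iterate this until the index is at most $k_0$.
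There are $O(2^k)$ terms.
Consider one with $m$ steps $j_1,\dots,j_m$, so that $\sum j_i=k+O(1)$.
For distinct integers $1\le k_i\le k$ we have
\begin{equation}\label{eq:prod}
\prod_{i=1}^m\frac k{k_i}\le\frac{k^k}{k!}\le3^k,
\end{equation}
so the numerical factor in this term is at most $C^kk^{-dm}$.
The remaining factor is bounded by finitely many $\|\cA\wt{E_{j_m}}\cdots\wt{E_{j_1}}f\|_*$, with $\cA$ in a fixed set.
By \eqref{eq:orderE} and Lemma \ref{lem:words}, these are at most $C^kk^{dm-2k}$.
Multiplying proves the last claim.
\end{proof}

Thus for $\bK$-finite $f$ the asymptotic expansion converges at $t=1$, and its sum is $F_1(f)=K(x,\tau)\Omega_\tau(f)$.

\subsection{The asymptotic analysis}\label{sect:asymp}
It remains to compute the terms.
The induction in Lemma \ref{lem:fuchs} applies equally to \eqref{eq:ode0}, and gives an expansion $\eta_t\sim\sum t^e(\log t)^m\eta_{e,m}$ with continuous coefficients.
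By uniqueness, $F_{e,m}(\varphi)=\ang{\eta_{e,m},\varphi}$ for compactly supported $\varphi$.
Therefore
\begin{equation}\label{eq:coeff}
F_{e,m}(f)=\lim_{R\to\infty}\ang{\eta_{e,m},\chi_Rf}.
\end{equation}

In this section $\lambda$ is \emph{generic}, meaning that it avoids a countable union of proper analytic subsets.
In particular, the intertwining operators and the systems \eqref{eq:gram} are invertible.

\subsubsection{The exponents}
Put $e_w=\rho(H)-\lambda(wH')$ for $w\in W/W_x$.
All elements of $W_\C H\subset i\ft\oplus\fa$ have the same length, so the only one whose projection to $\fa$ equals $wH'$ is $wH'$ itself.
Hence, for generic $\lambda$, the number $e_w$ is a simple root of $P$ and no other root is congruent to it modulo $\Z$.

We claim that the other roots do not contribute.
Let $e$ be the least exponent that occurs in its class modulo $\Z$, and let $m$ be maximal with $\eta_{e,m}\ne0$.
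By \eqref{eq:rel}, $\eta_{e,m}$ kills $\bar\fu\pi$ and satisfies $\eta_{e,m}\circ\pi(H)=-e\,\eta_{e,m}$.
So $-e$ is an eigenvalue of $H$ on $\pi_\bK/\bar\fu\pi_\bK$, where $\pi_\bK$ denotes the $\bK$-finite vectors.

This quotient is a Harish-Chandra module for $L_I$, and by Casselman's theorem each non-zero summand has non-zero $\bar\fn_I$-coinvariants \cite[\S\S3.8, 4.3]{W1}.
Thus $\pi_\bK/\bar\fn\pi_\bK$ has an irreducible quotient $\sigma_1\otimes e^{\lambda_1-\rho}$ with $e=\rho(H)-\lambda_1(H)$.
Comparing infinitesimal characters gives $\Lambda_{\sigma_1}+\lambda_1=s\Lambda$ for some $s\in W_\C$.
There are only countably many $\Lambda_{\sigma_1}$, so for generic $\lambda$ this forces $s$ to preserve $\fa$.
Then $s$ acts on $\fa$ as an element of $W$, and $\lambda_1=s\lambda$.
Hence $e$ is one of the $e_w$.

Since $e_w$ is a simple root and $P(e_w+k)\ne0$ for $k\ge1$, equation \eqref{eq:ode0} excludes logarithms.
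By \eqref{eq:coeff}, the expansions of both $\eta_t$ and $F_t(f)$ contain only the powers $t^{e_w+k}$ with $k\ge0$.

\subsubsection{The first term}
Write $\eta^{(k)}$ and $F^{(k)}$ for the coefficients of $t^{e_1+k}$.
For strictly antidominant $\Re\lambda$, a change of variables in the Jacquet integral gives
\[ t^{-e_1}\eta_t(f)=\int_{N_I}\int_{x\bar Ux^{-1}}f(u'xn)\,\psi'(t^{-H'}u't^{H'})^{-1}\psi(n)^{-1}du'\,dn . \]
As $t\to0$, the argument of $\psi'$ tends to $1$.
Dominated convergence gives
\begin{equation}\label{eq:first}
\eta^{(0)}=\Omega^I\circ M_x .
\end{equation}

To continue this identity in $\lambda$, consider $Z(s,f)=\int_0^1\eta_t(f)t^{-s-1}dt$ for a holomorphic family $f$.
By \eqref{eq:ode0}, the expression $P(s)Z(s,f)-\sum_jZ(s-j,\pi(E_j)f)$ consists of boundary terms at $t=1$, which are entire in $(s,\lambda)$.
So $Z$ is jointly meromorphic, with poles only where $s$ is a root of $P$ plus a non-negative integer.
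Its residue along $s=e_1$ is $-\eta^{(0)}(f)$.
Both sides of \eqref{eq:first} are therefore meromorphic, and it holds for all generic $\lambda$.

\subsubsection{The higher terms}
We show that
\begin{equation}\label{eq:higher}
F^{(k)}(f)=J_k(x,\tau)\,\Omega_{\tau^x}(M_xf)=J_k(x,\tau)\,S(x,\tau)\,\Omega_\tau(f).
\end{equation}
By \eqref{eq:ode0}, $\eta^{(k)}=\eta^{(0)}\circ\pi(A_k)$, where $A_0=1$, $A_k=0$ for $k<0$, and
\begin{equation}\label{eq:Ak}
P(e_1+k)A_k=\sum_jA_{k-j}E_j\qquad(k\ge1).
\end{equation}

Being a coefficient of $F_t$, the map $f\mapsto F^{(k)}(f)$ is a Whittaker functional.
So it equals $B_k\,\Omega_{\tau^x}\circ M_x$ for some $B_k\in\End(V)$.
To find $B_k$, choose $f$ so that $f'=M_xf$ lies in $C_c^\infty(N,V)$.
Then \eqref{eq:coeff} and \eqref{eq:first} give
\begin{equation}\label{eq:test}
B_k\int_Nf'\psi^{-1}=\int_U\int_{N_I}\bigl(\pi_{\tau^x}(A_k)\pi_{\tau^x}(u)f'\bigr)(n)\,\psi(nu)^{-1}dn\,du,
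\end{equation}
where the integrand has compact support.

The right side depends on $A_k$ only modulo $\bar\fu\,\cU(\fg)$ and $\cU(\fg)(X-d\psi(X))$, $X\in\fu$.
We may thus replace $A_k$ by some $D\in\cU(\fl_I)$.
Integration by parts on $N_I$ turns the right side into
\[ \int_U\int_{N_I}\omega_D(n)f'(nu)\psi(u)^{-1}dn\,du \]
with a smooth $\End(V)$-valued function $\omega_D$.
Since $f'$ is arbitrary, $B_k=\omega_D(1)$.

The vector fields on $N_I$ by which $\fl$ and $\bar\fn_I$ act vanish at $1$.
Their divergences there are $-2\rho_I$ and $0$, respectively.
Hence, for any $D\in\cU(\fl_I)$ and for $Y\in\fn_I$, $Z\in\fl$, $X\in\bar\fn_I$,
\[ \omega_{YD}=d\psi(Y)\omega_D,\qquad\omega_{DZ}(1)=\omega_D(1)\tau^\sharp(Z),\qquad\omega_{DX}(1)=0. \]
Let $\vartheta_0$ be the character of $\fn'$ equal to $d\psi$ on $\fn_I$ and to $0$ on $\bar\fu$.
We have shown that $B_k=\Phi(A_k)$, where $\Phi$ is the linear map on $\cU(\fg)$ given by
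\[ \Phi(YZX)=\vartheta_0(Y)\,\tau^\sharp(Z)\,\kappa(X)\qquad\bigl(Y\in\cU(\fn'),\ Z\in\cU(\fl),\ X\in\cU(\bar\fn')\bigr). \]

Now consider the right module $\End(V)\otimes_{\cU(\fl+\fn')}\cU(\fg)$, where $\fl$ acts on $\End(V)$ through $\tau^\sharp$ and $\fn'$ acts trivially.
Since $2\rho_I-\rho$ is the half-sum for $\fn'$, the center of $\cU(\fg)$ acts on it as on $\pi_\tau$.
In the product of its $\fa$-eigenspaces, form $\bv=\sum_\beta\sum_bc_b\otimes Z_b$.
By \eqref{eq:gram}, the component of $\bv Y$ in $\End(V)\otimes1$ is $d\psi_x(Y)$ for all $Y\in\cU(\fn')$.
As the systems \eqref{eq:gram} are invertible, such components determine a vector.
It follows that $\bv Y=d\psi_x(Y)\bv$.

Let $\bv_k$ be the part of $\bv$ with $\beta(H)=k$.
Then $\bv_kH=-(e_1+k)\bv_k$, so the formal sum $\sum t^{e_1+k}\bv_k$ satisfies the relations \eqref{eq:rel}, and hence \eqref{eq:ode0}.
Therefore $\bv_k=\bv_0A_k$.
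Checking on products $YZX$ shows that $(1\otimes\kappa)(\bv_0E)=\Phi(E)$ for all $E\in\cU(\fg)$.
Thus $B_k=(1\otimes\kappa)(\bv_k)=J_k(x,\tau)$, which proves \eqref{eq:higher}.

\subsubsection{The other Weyl elements}
We have $\Omega'_\tau=S'(w,\tau)^{-1}\Omega'_{\tau^w}\circ M_w$, and the exponent $e_w$ for $\tau$ is the exponent $e_1$ for $\tau^w$.
By \eqref{eq:higher}, the coefficient of $t^{e_w+k}$ in $F_t(f)$ is
\[ S'(w,\tau)^{-1}J_k(x,\tau^w)\,S(x,\tau^w)\,S(w,\tau)\,\Omega_\tau(f). \]
The vectors $\Omega_\tau(f)$ with $f\in\pi_\bK$ span $V$.
So Lemma \ref{lem:fuchs} at $t=1$ gives \eqref{eq:main} for generic $\lambda$, once we know that each series $J$ converges.
The next section proves convergence and meromorphy.

\section{Bounds for the power series}\label{sect:bounds}
Put $\Upsilon(\varrho)=\sum_\gamma y_\gamma\varrho^{-h_\gamma}$.

\begin{lem}\label{lem:Jk}
There is a constant $C$, depending only on $G$ and $\psi$, such that for $k\ge1$ and $\varrho\ge k+|\Lambda|$,
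\begin{equation}\label{eq:Jk}
\|J_k(x,\tau)\|\le(C\Upsilon(\varrho))^k\sum_{0<k_1<\dots<k_m=k}\frac{\varrho^{dm-k}}{\prod_i|P(e_1+k_i)|}.
\end{equation}
\end{lem}

\begin{proof}
By continuity we may assume that $\lambda$ is generic.
Each $\eta^{(k)}$ satisfies \eqref{eq:NI}, so Lemma \ref{lem:order} gives
\[ P(e_1+k)\ang{\eta^{(k)},\varphi}=\sum_j\ang{\eta^{(k-j)},\wt{E_j}\varphi}. \]
Iterating this, and using \eqref{eq:first} and \eqref{eq:higher}, we get for $f'\in C_c^\infty(N,V)\subset\pi_{\tau^x}$
\[ J_k\int_Nf'\psi^{-1}=\sum\frac1{\prod_iP(e_1+k_i)}\int_N\bigl(\wt{E_{j_1}}\cdots\wt{E_{j_m}}f'\bigr)(u(n),n)\,\psi(n)^{-1}dn . \]
The sum is over $j_1+\dots+j_m=k$ with $1\le j_i\le d$, and $k_i=j_1+\dots+j_i$.
We view symbols here as functions on $U\times N$, and $u(n)$ is the image of $n$ in $N_I\backslash N$.
All the operators have polynomial coefficients, so the identity extends to Schwartz functions $f'$.

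Rescale both variables by $u=\varrho^hu'\varrho^{-h}$ and $n=\varrho^hn'\varrho^{-h}$.
For a unit vector $\xi\in V$ take
\[ f'(n)=\psi(n)\exp(-k|n'|^2)\,\xi, \]
where $|n'|$ is the Euclidean norm in exponential coordinates.

For $Z\in\fg_{-j}$, $j\ge0$, the operator $\pi_{\tau^x}(Z)$ is the sum of a vector field and a multiplier, both homogeneous of degree $j$, and the multiplier has coefficients $O(1+|\Lambda|)$.
Also $\psi(n)$ is the exponential of $\varrho$ times a fixed linear function of $n'$.
So after rescaling and conjugating by $\psi$, each elementary operator of order $b$ takes the form
\[ \varrho^b\Bigl(p_0+k^{-1}\sum p_i\partial_i\Bigr), \]
where the $p_i$ are polynomials in $(u',n')$ with bounded degrees and coefficients.
Here we used $\varrho\ge k+|\Lambda|$.

Apply Cauchy's estimate on unit polydiscs, shrinking the radius by $c/k$ at each step.
A product of $O(k)$ such operators of total order $r$, applied to the Gaussian and restricted to $u=u(n)$, is then at most
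\[ \varrho^rC^k(1+|n'|)^{Ck}\exp(-k|n'|^2/2). \]
The integral of this over $n'$ is at most $C_1^k\varrho^r$, while the Gaussian itself has integral $\asymp k^{-(\dim N)/2}$.
By \eqref{eq:Ej} and \eqref{eq:orderE}, each $\wt{E_j}$ therefore contributes a factor $O(\varrho^{d-j}\Upsilon(\varrho)^j)$, and \eqref{eq:Jk} follows.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}(2)]
For $\lambda$ in a compact set there is a $k_0$ with $|P(e_1+k)|\ge k^d/2$ for $k>k_0$.
Take $\varrho=k+O(1)$ in \eqref{eq:Jk}, so that $\Upsilon(\varrho)\ll1/k$.
Using \eqref{eq:prod}, we get
\[ \|J_k(x,\tau)\|\prod_{1\le i\le k_0}|P(e_1+i)|\le C^kk^{-2k}. \]
No factor $P(e_1+i)$ vanishes identically in $\lambda$.
Hence $J$ is meromorphic and satisfies the stated bound.
Since \eqref{eq:main} holds on a dense set, it holds identically.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
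Let $k\ge1$.
We have
\[ P(e_1+k)=k\prod_{H''\ne H'}(k+\zeta_{H''}),\qquad\zeta_{H''}=\Lambda(H''-H'). \]
Some $\zeta_{H''}$ may be small even away from the walls, and we deal with this by the maximum principle.
Fix a real $\lambda_0\in\fa^*$ with $\lambda_0(H''-H')\ne0$ for all $H''\ne H'$, and replace $\lambda$ by $\lambda+z\lambda_0$.
If $\varepsilon$ is small in terms of $\delta$, the imaginary part stays regular for $|z|\le\varepsilon T$.
By Section \ref{sect:series}, $J_k$ is holomorphic in this disc.

Consider the squares $\max(|\Re z|,|\Im z|)=r$ with $\varepsilon T/4\le r\le\varepsilon T/2$.
Each $\zeta=\zeta_{H''}$ is an affine function of $z$ with fixed non-zero real slope.
For small $c>0$ and large $T$, all but a small proportion of these $r$ satisfy the following conditions for every $\zeta$.
On the horizontal sides $|\Im\zeta|\ge cT$.
On the vertical sides $|\Re\zeta|\ge cT$ and $\operatorname{dist}(\Re\zeta,\Z)\ge c$.
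Fix such a square, and put $\varrho=k+2T$.

On this square, any $m$ distinct integers $1\le k_i\le k$ satisfy
\[ \prod_i\frac\varrho{|k_i+\zeta|}\le C^k. \]
Indeed, if $k\le cT/2$, each factor is bounded.
Otherwise $\varrho\ll k$ and $\prod_i|k_i+\zeta|\ge C^{-m}m!$, and we use $k^m/m!\le3^k$.

Together with \eqref{eq:prod}, this bounds each of the $2^{k-1}$ summands in \eqref{eq:Jk} by
\[ C^k\varrho^{dm-k}\varrho^{-(d-1)m}k^{-m}=C^k\varrho^{m-k}k^{-m}\le C^kk^{-k}. \]
This is the required bound on the square, and the maximum principle gives it at $z=0$.
\end{proof}

\section{Split and complex groups}
We prove Theorem \ref{thm:complex}.
Here $\dim V=1$ and $S'=S$, so the outer factors in \eqref{eq:main} cancel.

\subsection{The gamma factors}
We recall the computation of the local coefficient; compare \cite{Sh}.
In $SL(2,F)$ write $n(v)=\left(\begin{smallmatrix}1&v\\0&1\end{smallmatrix}\right)$ and $\xi=\tau\circ\alpha^\vee$.
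Then $f(n(u)\dot wn(v))=\xi(-u)|u|_F^{-1}f(n(v-1/u))$, so
\[ M_{\dot w}f(n(v))=\int_F\xi(r)^{-1}f(n(v+r))\frac{dr}{|r|_F}. \]
Taking Fourier transforms gives $S(\dot w,\tau)=\Gamma_F(\xi^{-1})$.

In general, factor $M_{\dot w}$ along a reduced word.
If $x=l\dot w$ is relevant, then $l$ is central in $xL_Ix^{-1}$, and a change of variables gives $M_x=\tau(l)\delta_N(l)^{1/2}M_{\dot w}$.
Therefore
\[ S(x,\tau)=\tau(l)\,\delta_N(l)^{1/2}\prod_{\alpha>0,\ w^{-1}\alpha<0}\Gamma_F\bigl((\tau\circ\alpha^\vee)^{-1}\bigr), \]
and \eqref{eq:main} gives the formula for $K$.

\subsection{The factorization}
Define $\sJ_w(y,\mu)$ to be the series of Section \ref{sect:series} for the split real form.
Its $k$-th term is a homogeneous polynomial of degree $k$ in the non-constant coordinates of $y$.
By Section \ref{sect:bounds}, this term is $O(C^k/k!^2)$ on the real unit cube.
Its coefficients then satisfy a bound of the same shape, so the series is entire in $y$.

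For $F=\C$, the map $X\mapsto(X,\bar X)$ identifies $\fg\otimes_\R\C$ with two copies of the complex Lie algebra.
Under this identification, $d\psi$ takes the value $2\pi i$ on the pinning vectors of each copy.
The element $x$ acts as $(l\dot w,\bar l\dot w)$, and $d\tau=(\mu,\mu')$.
Refine the grading by $\beta$ to the grading by pairs of elements of the root lattice.
Then the matrix and the right side of \eqref{eq:gram}, and the form $\kappa$, are tensor products of the corresponding objects for the two copies.
Hence $J(x,\tau)=\sJ_w(y,\mu)\,\sJ_w(\bar y,\mu')$.

\subsection{The two explicit series}
Let $X_{\pm\alpha}$ be Chevalley generators.
After conjugation by $x$, the vector $\bv$ of Section \ref{sect:asymp} lies in the completed right Verma module whose generator is killed by $\fn$ and has $\fa$-eigenvalue $\mu+\rho$.
It satisfies $\bv X_\alpha=2\pi i\,\bv$ for simple $\alpha$.
The form $\kappa$ becomes $\kappa_x=\kappa\circ\Ad(x^{-1})$.

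For the long element, $\kappa_x$ is the character of $\bar\fn$ with $X_{-\alpha}\mapsto-2\pi i\,\alpha(l)$.
Apply the Casimir element to $\bv$, and then apply $\kappa_x$.
This gives
\[ \bigl(\ang{\beta,\beta}+2\ang{\mu,\beta}\bigr)J_\beta=-4\pi^2\sum_{\alpha\in\Delta}\ang{\alpha,\alpha}\,\alpha(l)\,J_{\beta-\alpha}, \]
where $J_\beta$ now denotes the term proportional to $\beta(l)$.
For $GL(3)$, the terms of \eqref{eq:long} solve this recursion because, with $a=\mu_{12}$ and $b=\mu_{23}$,
\begin{multline*}
n_1(n_1+a)(n_1+a+b)+n_2(n_2+b)(n_2+a+b)\\
=(n_1+n_2+a+b)(n_1^2-n_1n_2+n_2^2+an_1+bn_2).
\end{multline*}

For the element in \eqref{eq:voronoi}, let $X_{ij}$ be the matrix units.
Then $\Ad(x)\fu$ is spanned by the $X_{nj}$ with $j<n$, and $\kappa_x(X_{nj})=(-1)^{n-1}2\pi i\,y_{n-1}\delta_{j1}$.
The Capelli element
\[ \sum_{s\in S_n}\sgn(s)\,a_{1,s(1)}\cdots a_{n,s(n)},\qquad a_{ij}=X_{ij}+\delta_{ij}(z-\rho_i), \]
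is central and acts on $\bv$ by $\prod_j(z+\mu_j)$.
Take the part of degree $k$ of this identity at $z=k-\mu_n$, and apply $\kappa_x$.

The terms with $s(n)=n$ vanish, since $a_{nn}$ acts in degree $k$ by $z+\mu_n-k$.
The terms with $1<s(n)<n$ are killed by $\kappa_x$.
If $s(n)=1$, the Whittaker property of $\bv$ forces $s(1)=2$, then $s(2)=3$, and so on.
Only this $n$-cycle survives, and we obtain
\[ J_k\prod_{j=1}^n(k+\mu_{jn})=(2\pi i)^ny_{n-1}J_{k-1}. \]
This proves \eqref{eq:voronoi}, and with it Theorem \ref{thm:complex}.

\end{document}
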